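# The sharp sparsity threshold for root-n consistent treatment effect estimation with one arbitrary nuisance parameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that either the propensity score or the outcome regression is an $s$-sparse generalized linear model in $p$ covariates, and that the other is arbitrary. Liu, Wang and Wang (2023) estimated the average treatment effect at rate $1/\sqrt n$ when $s\ll\sqrt n/\log p$, without knowing which model is the sparse one, and proposed this condition as minimal. We show that $s\ll\sqrt n/\log(e+p/n)$ suffices for every $p$, and that this threshold is sharp when $p/n\to\infty$. When $p/n\to0$ and the links are smooth, we show that $s\le n^{1-c}$ suffices for any $c>0$. In particular, no sparsity is needed if $p\le n^{1-c}$. Our estimators involve only convex optimization, and their confidence intervals are valid whichever model is correct. They attain the nonparametric efficiency bound whenever the arbitrary nuisance parameter can be estimated consistently, at any rate.

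## 1 Introduction

Many causal parameters depend on nuisance functions that are much harder to estimate than the parameter itself. The standard example is the mean potential outcome $\tau=\mathbb E[Y(1)]$, which we call the average treatment effect (ATE). Let $X\in\mathbb R^p$ be the covariates and $T$ a binary treatment. The nuisance parameters are the propensity score (PS) $\pi(X)=\mathbb E[T\mid X]$ and the outcome regression (OR) $r(X)=\mathbb E[Y\mid X,T=1]$. With $a=1/\pi$, the nonparametric efficient influence function (Robins et al., 1994; Hahn, 1998) is

$$\mathsf{IF}=H(r,a)-\tau,\qquad H(r,a)=r(X)+Ta(X)\{Y-r(X)\}.\tag{1}$$

Suppose that $\pi$ and $r$ are generalized linear models (GLMs) with sparsities $s_\pi$ and $s_r$. Averaging $H$ at lasso estimates is then $\sqrt n$-consistent if $s_\pi s_r\ll n/\log^2p$ (Chernozhukov et al., 2018). Liu, Wang and Wang (2023), henceforth LWW, removed all structure from one of the two functions. Their Double-Calibration estimator is $\sqrt n$-consistent if $s:=s_\pi\wedge s_r\ll\sqrt n/\log p$, up to a further logarithmic factor when $p<n$. Their work was motivated by the following question.

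**Problem\*.** *Exactly how much sparsity does $\sqrt n$-consistent estimation of $\tau$ require, and can one estimator succeed under that requirement alone?*

We show that the answer depends on $p$ through $p/n$. For $p\gg n$ the threshold is

$$s\ll\frac{\sqrt n}{\log(e+p/n)}.\tag{sharp sparsity}$$

For $p\ll n$ there is no barrier near $\sqrt n$ at all.

### 1.1 Literature overview and our contribution

Athey et al. (2018) and Hirshberg and Wager (2021) treat a sparse OR with an arbitrary PS. Wang and Shah (2024) treat the reverse case. All need $s\ll\sqrt n/\log p$. Bradic et al. (2019b) require both functions to be sparse, while Smucler et al. (2019) and Tan (2020) require sparse limits for both fits. LWW is the closest work to ours.

The belief that $\sqrt n/\log p$ is optimal rests on lower bounds such as those of Cai and Guo (2017), Bradic et al. (2019a) and Wang and Shah (2024). The bounds of Cai and Guo, and their recent extension by Xie and Huang (2026), assume $s\lesssim p^{\kappa}$ with $\kappa<1/2$. They therefore do not locate the threshold when $p$ is close to $n$. Results for linear regression with $s\gg\sqrt n$ and $p>n$ use a known design covariance or a sparse precision matrix (Javanmard and Montanari, 2018).

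For dense nonlinear models, Su et al. (2023) and Lin et al. (2024) obtain $\sqrt n$-consistency up to $p\approx n^{2/3}$. Bias corrections of arbitrary order appear in Koltchinskii and Li (2026), Chang and Kuchibhotla (2026) and Bonhomme et al. (2026). Chang and Kuchibhotla reach $p\log^2n\ll n$ for linear projection parameters. Bonhomme et al. require polynomial rates for both the nuisance parameter and an inverse Jacobian.

We prove three results, with one nuisance parameter arbitrary and its identity unknown.

1. Under (sharp sparsity), a Screened-Calibration estimator is $\sqrt n$-consistent and, after studentization, asymptotically normal (Theorem 5). It is efficient if the arbitrary nuisance parameter is consistently estimable. LWW left efficiency as a conjecture, and their program can be non-convex.
2. If $p/n\to\infty$ and $s\gg\sqrt n/\log(p/n)$, no estimator is uniformly $\sqrt n$-consistent (Theorem 6).
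3. If $p/n\to0$ and the links are smooth, the conclusions of the first result hold for $s\le n^{1-c}$ (Theorem 7).

| Dimension | LWW | This paper |
|---|---|---|
| $p=n^{1-c}$ | $s\ll\sqrt n/\log n$ | no sparsity |
| $p=n^{1-o(1)}\ll n$ | $s\ll\sqrt n/\log n$ | $s\le n^{1-c}$ |
| $p\asymp n$ | $s\ll\sqrt n/\log n$ | $s\ll\sqrt n$ |
| $n\ll p=n^{1+o(1)}$ | $s\ll\sqrt n/\log n$ | $s\ll\sqrt n/\log(p/n)$, sharp |
| $p\ge n^{1+c}$ | $s\ll\sqrt n/\log p$ | same order, sharp |

*Table 1. Sufficient conditions for $\sqrt n$-consistency. Convexity, studentization and efficiency are obtained in every row.*

Several ingredients are borrowed.

- Residual balancing comes from the papers above, and the use of separate folds for the two nuisance parameters from Newey and Robins (2018).
- Our screening is a stagewise greedy method (Shalev-Shwartz et al., 2010; Donoho et al., 2012).
- Repeated balancing of the large coordinates follows the idea of Lyubarskii and Vershynin (2010). The resulting $\sqrt{\log(p/n)}$ is familiar from Spencer (1985).
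- Products of independent estimates in Taylor polynomials are used as in Koltchinskii and Li (2026).
- The lower bound adapts the sparse mixture argument of Collier et al. (2017).

### 1.2 Notation and organization of the paper

We split $N$ i.i.d. observations into a fixed number of folds of size $n\asymp N$. These include a training fold, an auxiliary fold and a main fold. A *fresh* batch is disjoint from these three and from every other batch used.

Averages over a batch $B$, the auxiliary fold and the main fold are $\mathbb P_B$, $\mathbb P_{\rm aux}$ and $\mathbb P_0$. The operator $P$ integrates over a new observation with the data held fixed. The corresponding $L_q$ norms are $\|\cdot\|_{B,q}$ and $\|\cdot\|_{P,q}$.

For a vector $v$, $\|v\|$ is the Euclidean norm, and $v_I$ sets the coordinates outside $I$ to zero. The set $\mathrm{top}_k(v)$ indexes the $k\wedge p$ largest coordinates in absolute value, and $\|v\|_{(k)}=\|v_{\mathrm{top}_k(v)}\|$. Every other coordinate is at most $\|v\|_{(k)}/\sqrt k$ in absolute value. Constants in $\lesssim$ depend only on the links, on the constants in the conditions and, in Section 4, on $K$.

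Section 2 defines the estimator, Section 3 analyzes it, and Section 4 treats $p\ll n$. Section 5 concludes. Proofs are in the Appendix.

## 2 Average treatment effects: the Screened-Calibration estimator

Fix a constant $M$. The distribution may change with $n$.

**Condition 1.** $Y=Y(T)$, $Y(1)\perp T\mid X$, and $1/M\le\pi(X)\le1-1/M$.

**Condition 2.** $|Y|\le M$ and $\mathrm{var}(Y\mid X,T=1)\ge1/M$. The first coordinate of $X$ is $1$. Moreover $\|X\|_\infty\le M$, $P[XX^\top]\succeq I/M$, and the sub-Gaussian norm of $v^\top X$ is at most $M\|v\|$ for all $v$.

**Condition 3.** The fixed links $\psi:\mathbb R\to\mathbb R$ and $\phi:\mathbb R\to(0,1)$ are $C^3$ with positive first derivatives. For some $s\ge1$, at least one of the following holds:

(i) $r(X)=\psi(X^\top\beta)$, with $\|\beta\|_0\le s$ and $|X^\top\beta|\le M$;

(ii) $\pi(X)=\phi(X^\top\gamma)$, with $\|\gamma\|_0\le s$ and $|X^\top\gamma|\le M$.

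We treat the two *sides* in a common notation.

| Side | $D$ | $Z$ | $g$ | $h$ | $\theta$ | $g^*$ | $h^*$ | $W(f^\dagger)$ |
|---|---|---|---|---|---|---|---|---|
| OR | $T$ | $Y$ | $\psi$ | $\psi$ | $\beta$ | $r$ | $r$ | $1-Tf^\dagger$ |
| PS | $1$ | $T$ | $\phi$ | $1/\phi$ | $\gamma$ | $\pi$ | $a$ | $T(Y-f^\dagger)$ |

A side is *correct* if its part of Condition 3 holds. We call $(X,D)$ the design. The noise $\nu=D(Z-g^*)$ has mean zero given the design.

Once a side is fixed, a dagger marks objects of the opposite side, and the argument of the fixed side is written first in $H$. For any functions $f,f^\dagger$ of $X$,

$$\begin{gathered}H(f,f^\dagger)=H(h^*,f^\dagger)+W(f^\dagger)(f-h^*),\\ PH(h^*,f^\dagger)=\tau,\qquad \mathbb E[W(f^\dagger)\mid X]=\pi\,(h^{*\dagger}-f^\dagger).\end{gathered}\tag{2}$$

The training fold supplies a pilot $\hat\theta$ for each side.

**Condition 4.** On a correct side, with probability tending to one, $\|\hat\theta\|_0\lesssim s$ and $\|\hat\theta-\theta\|\lesssim\varepsilon:=\sqrt{s\log(p\vee n)/n}$.

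**Remark 1.** LWW assume the usual $\ell_1$ and $\ell_2$ lasso rates. Hard thresholding such a pilot at $\lambda=\sqrt{\log(p\vee n)/n}$ gives Condition 4.

Under Conditions 1–3 such pilots exist whenever $\varepsilon\to0$. Extend $g$ affinely outside $[-M,M]$, let $\Gamma$ be an antiderivative, and minimize the training average of $D\{\Gamma(X^\top\vartheta)-ZX^\top\vartheta\}$ plus $C\lambda\|\vartheta\|_1$. By Hoeffding's inequality, the gradient at $\theta$ has sup-norm $O(\lambda)$. Also $\Gamma''\gtrsim1$, and the rows $DX$ have restricted eigenvalues bounded below with probability tending to one (Rudelson and Zhou, 2013). The standard lasso bounds follow (Bickel et al., 2009).

Relative to LWW, we add a third derivative, $\psi'>0$, a bounded OR index, and lower bounds on the design eigenvalues and the outcome variance. The last is used only for asymptotic normality.

The training fold may also supply arbitrary estimates $\bar r\in[-M,M]$ and $\bar\pi\in[1/M,1]$. They matter only for efficiency, and constants are allowed. Put $(\bar g,\bar h)=(\bar r,\bar r)$ on the OR side and $(\bar g,\bar h)=(\bar\pi,1/\bar\pi)$ on the PS side.

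### 2.1 Preliminary: refitting and screening

Let $g_l(X)$ and $h_l(X)$ be $g^{(l)}/l!$ and $h^{(l)}/l!$, evaluated at $X^\top\hat\theta$ clipped to $[-M-1,M+1]$. These functions are bounded and $g_1\gtrsim1$, whether or not the side is correct. Put $U=D(Z-g_0)$.

The *refit* on a coordinate set $S$ and a batch $B$ is

$$b=\hat\Sigma^{-1}\mathbb P_B[X_SU],\qquad\hat\Sigma=\mathbb P_B[Dg_1X_SX_S^\top].\tag{3}$$

The inverse is taken on $\mathbb R^S$ and is read as zero if it does not exist.

Choose $L\ge\log(e+p/n)$ with $L\to\infty$. For $1\le t\le J:=\lceil(\log n)^{2/3}\rceil$, set

$$n_t=\lfloor n/(2t^2)\rfloor,\qquad k_t=\lfloor4^{-t}nL^{-3/2}\rfloor,\qquad\rho_t=t^22^{-t}L^{-1/4}.\tag{4}$$

Batches of sizes $n_1,\dots,n_J$ fit into one fold.

Screening starts from $S_{J+1}=\{1\}$ and runs through $t=J,\dots,1$. At step $t$, compute the refit $b$ on $S_{t+1}$ from a fresh batch of size $n_t$. With a second fresh batch $B$ of that size, set

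$$S_t=S_{t+1}\cup\mathrm{top}_{k_t}\big(\mathbb P_B[X(U-Dg_1X^\top b)]\big).\tag{5}$$

For large $n$ we have $|S_t|\le2k_t$.

### 2.2 Calibrating one side

Let $W=W(\bar h^\dagger)$, $\ell_1=\mathbb P_{\rm aux}[Wh_1X]$ and $Q_0=\mathbb P_{\rm aux}[Wh_2XX^\top]$. For $t=1,\dots,J$, take three fresh batches of size $n_t$. Two of them give refits $b_t,b_t'$ on $S_t$. On the third, $B_t$, define the imbalance $z_t(w)=\ell_t-\mathbb P_{B_t}[wDg_1X]$ and solve the convex program

$$w_t\in\arg\min_{w\in\mathbb R^{n_t}}\ \|w\|_{B_t,4}+\Big(\|z_t(w)\|_{(k_t)}/\rho_t-C_0\mathbf 1_{\{t=1\}}\Big)_+,\tag{6}$$

where $C_0$ is a large constant. Then update

$$\begin{aligned}Q_t&=\mathbf 1_{\{t=1\}}Q_0-\mathbb P_{B_t}[w_tDg_2XX^\top],\\ y_t&=z_t(w_t)+Q_t(b_t+b_t'),\\ \ell_{t+1}&=(y_t)_{S_t\cup\,\mathrm{top}_{k_t}(y_t)}.\end{aligned}\tag{7}$$

The singly calibrated estimator of this side is

$$\hat\tau_{\rm SC}=\mathbb P_0H(h_0,\bar h^\dagger)+\sum_{t=1}^J\big(\mathbb P_{B_t}[w_tU]-b_t^\top Q_tb_t'\big).\tag{8}$$

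**Remark 2.** The usual bias bound multiplies an $\ell_\infty$ imbalance by an $\ell_1$ estimation error. Each factor carries $\sqrt{\log p}$. Update (7) passes the badly balanced coordinates and the screened coordinates to the next stage. On the coordinates left behind, each factor carries only $\sqrt L$.

### 2.3 Combining the two sides

From here on, batches have size $n$, and we write $S=S_1$ and $k=k_1$. On each side, two fresh refits $b_1,b_2$ on $S$ give

$$\tilde h=h_0+h_1X^\top b_1+h_2(X^\top b_1)(X^\top b_2),\qquad\hat\tau_{\rm RF}=\mathbb P_0H(\tilde h,\tilde h^\dagger).\tag{9}$$

We cannot always tell which side is correct. Instead, we test whether $\hat\tau_{\rm RF}$ is sensitive to the coefficients of a side. If it is, the opposite side must be wrong. If it is not, no calibration is needed.

For each side, compute three replicates $\hat G^{(1)},\hat G^{(2)},\hat G^{(3)}$ of

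$$\hat G=\mathbb P_B\big[W(\tilde h^\dagger)(h_1+2h_2X^\top b)X\big].\tag{10}$$

Each replicate uses a fresh $B$, a fresh refit $b$ on $S$, and fresh refits in $\tilde h^\dagger$. Let $I=S\cup\mathrm{top}_k(\hat G^{(1)})$. Reject the *opposite* side if

$$\|\hat G^{(1)}\|_{(k)}>C_0\rho_1\quad\text{or}\quad\langle\hat G^{(2)}_I,\hat G^{(3)}_I\rangle>n^{-1/2}.\tag{11}$$

Also reject a side if, on a fresh batch, its own residual satisfies

$$|\mathbb P_B[U(\bar g-g_0)]|>1/\log n.\tag{12}$$

If exactly one side is rejected, the **Screened-Calibration estimator** $\hat\tau$ is $\hat\tau_{\rm SC}$ of the other side. Otherwise $\hat\tau=\hat\tau_{\rm RF}$.

To estimate the variance, attach the pair $(w_1,B_1)$ to $\hat\tau_{\rm SC}$. Attach to $\hat\tau_{\rm RF}$ one pair $(w,B)$ for each side, where $B$ and $\hat\Sigma$ belong to $b_1$ and

$$w=\hat\ell^\top\hat\Sigma^{-1}X_S,\qquad\hat\ell=\mathbb P_{\rm aux}[W(\tilde h^\dagger)h_1X_S].\tag{13}$$

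With $\hat H$ the function averaged over the main fold, let

$$\hat\sigma^2=\mathbb P_0(\hat H-\mathbb P_0\hat H)^2+\sum_{\text{attached }(w,B)}\frac n{|B|}\,\mathbb P_B[w^2U^2].\tag{14}$$

## 3 Average treatment effects: theoretical analysis

In Sections 3.1 and 3.2 we assume Conditions 1–4, take $C_0$ large enough in terms of $M$ and the links, and suppose that

$$\eta^2:=sL/n=o(n^{-1/2}).$$

If $p/n\to\infty$, one may take $L=\log(e+p/n)$, which requires no knowledge of $s$. In general, any sequence $s$ obeying (sharp sparsity) is covered by letting $L/\log(e+p/n)$ diverge slowly enough.

We condition on a training fold for which Condition 4 holds. The matrix $\Sigma=P[Dg_1XX^\top]$ has eigenvalues bounded above and away from zero on either side. Let $\Pi_S$ be the $\Sigma$-orthogonal projection onto $\mathbb R^S$, and let $\|v\|_\Sigma^2=v^\top\Sigma v$. On a correct side, put $\delta=\theta-\hat\theta$.

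### 3.1 Theoretical properties of one side

**Lemma 1.** *Let $S$ be fixed, $|S|=o(|B|)$ and $|B|\ge\sqrt n$. After the refit (3) is set to zero on a suitable event of probability $O(e^{-c|B|})$, it satisfies the following. Here $\mu=\mathbb Eb$, $\xi=b-\mu$, and $v$ is any fixed vector.*

*(a) On either side, $\|b\|\lesssim1$, $\|\mu\|\lesssim\|g^*-g_0\|_{P,2}$ and $\|\mathrm{cov}(\xi)\|_{\rm op}\lesssim1/|B|$. Also $\|v^\top\hat\Sigma^{-1}X_S\|_{B,4}=O_P(\|v\|)$.*

*(b) On a correct side,*

$$\|\mu-\Pi_S\delta\|\lesssim\sqrt{|S|/|B|}\,\|\delta-\Pi_S\delta\|+\varepsilon^2,\qquad v^\top\xi=v^\top\hat\Sigma^{-1}\mathbb P_B[X_S\nu]+O_P\big(\varepsilon\|v\|/\sqrt{|B|}\big).$$

Only $O(J)$ refits are used, so this truncation changes the procedure with probability $o(1)$. We analyze the truncated version.

The pilot has squared error of order $s\log(p\vee n)/n$. The next lemma shows that at most order $sL/n$ of it lies outside $S_1$.

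**Lemma 2.** *On a correct side, $d_t:=\|\delta-\Pi_{S_t}\delta\|_\Sigma^2$ satisfies $\mathbb Ed_t\lesssim t^4\eta^2$ for all $t\le J$. Moreover $\|\delta_{S_t^c}\|_1\lesssim\sqrt{sd_t}$.*

**Theorem 3.** *On a correct side,*

$$\hat\tau_{\rm SC}-\tau=(\mathbb P_0-P)H(h^*,\bar h^\dagger)+\mathbb P_{B_1}[w_1\nu]+o_P(n^{-1/2}).$$

*With probability tending to one, $\|w_1\|_{B_1,4}\lesssim\|\bar h^\dagger-h^{*\dagger}\|_{B_1,4}$.*

### 3.2 Theoretical properties when the correct side is unknown

Given the screening, the mean of $\tilde h$ is $h^\circ=h_0+h_1X^\top\mu+h_2(X^\top\mu)^2$. By (2), the bias of $\hat\tau_{\rm RF}$ is then $P[W(h^{\circ\dagger})(h^\circ-h^*)]$.

**Lemma 4.** *Fix a correct side. It is rejected with probability $o(1)$. On the event that the opposite side is not rejected, $P[W(h^{\circ\dagger})(h^\circ-h^*)]=o_P(n^{-1/2})$.*

A wrong model that escapes rejection is therefore harmless. This gives the main result.

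**Theorem 5.** *Assume Conditions 1–4 and $sL=o(\sqrt n)$.*

*(i) We have $\hat\tau-\tau=O_P(n^{-1/2})$, $\hat\sigma=O_P(1)$ and $\sqrt n(\hat\tau-\tau)/\hat\sigma\rightsquigarrow\mathcal N(0,1)$.*

*(ii) Suppose also that the side opposite to a correct side has $\|\bar g^\dagger-g^{*\dagger}\|_{P,2}=o_P(1)$. Let $\hat\tau_{\rm cf}$ average $\hat\tau$ over the cyclic shifts of the folds. Then*

$$\sqrt N(\hat\tau_{\rm cf}-\tau)=\frac1{\sqrt N}\sum_{i=1}^N\mathsf{IF}_i+o_P(1).$$

Part (i) holds along every sequence of distributions obeying the conditions. With the pilots of Remark 1, it is therefore uniform over Conditions 1–3.

### 3.3 Necessity

**Theorem 6.** *Let $p/N\to\infty$, $\log p\le N$ and $s\ge2$, and let $M$ be large enough in terms of the links. Let $\mathcal P$ be the class of distributions obeying Conditions 1–3. For some $c>0$,*

$$\liminf_{N\to\infty}\ \inf_{\check\tau}\ \sup_{P\in\mathcal P}\ \Pr\left(|\check\tau-\tau|\ge c\min\Big\{\frac{s\log(p/N)}N,\sqrt{\frac{\log(p/N)}N}\Big\}\right)\ge\frac12.$$

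*This remains true if both sides are correct and the law of $X$ is known.*

If $s\log(p/N)/\sqrt N\to\infty$, both terms in the minimum are of larger order than $N^{-1/2}$. Theorems 5 and 6 thus determine the order of the threshold in Problem\* for $p\gg n$.

## 4 Extension to dense models when $p\ll n$

When $p=o(n)$, we can refit on all coordinates, and only the nonlinearity of the links remains. Fix an integer $K\ge2$ and put $b^{(0)}=0$. Given copies $b_1,\dots,b_K$ of $b^{(t-1)}$ built from disjoint folds, and a fresh fold $B$, define

$$b^{(t)}=\hat\Sigma^{-1}\mathbb P_B\Big[X\Big\{U-D\sum_{l=2}^Kg_l\prod_{i\le l}X^\top b_i\Big\}\Big],\qquad\hat\Sigma=\mathbb P_B[Dg_1XX^\top].\tag{15}$$

On each side, take $K$ independent copies $b_1,\dots,b_K$ of $b^{(K)}$ and set

$$\tilde h=\sum_{l=0}^Kh_l\prod_{i\le l}X^\top b_i.$$

If (12) rejects a side, replace its $\tilde h$ by $\bar h$. Let $\hat\tau_K=\mathbb P_0H(\tilde h,\tilde h^\dagger)$.

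Define $\hat\sigma$ by (13) and (14), with $S=\{1,\dots,p\}$, with $B$ the last fold used by $b_1$, and with $w=0$ on a rejected side. The number of folds depends only on $K$.

**Theorem 7.** *Assume Conditions 1–4 with $C^{K+1}$ links. If $p=o(n)$ and $s\log n=o(n^{K/(K+1)})$, then both conclusions of Theorem 5 hold for $\hat\tau_K$.*

Linear, logistic, probit and exponential links permit every $K$. Choosing $K>1/c$ covers all $s\le n^{1-c}$, including fully dense models with $p\le n^{1-c}$. The ratio $p/n$ may tend to zero arbitrarily slowly, because (15) inverts the Gram matrix of the very fold it averages over.

## 5 Concluding remarks

The condition $s\ll\sqrt n/\log p$ is minimal when $p\ge n^{1+c}$. It is not minimal when $p=n^{1+o(1)}$, and it is far from minimal when $p\ll n$.

Some questions remain open. For $p\asymp n$ we prove that $s\ll\sqrt n$ suffices, but we have no matching lower bound. For $p\ll n$ we do not cover $s=n^{1-o(1)}$. We also do not analyze the boundary $s\asymp\sqrt n/\log(p/n)$. Finally, our estimators use many folds, and we make no claim about their performance at moderate sample sizes.

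## Appendix A. Proofs of the results concerning Section 3

### A.1 Preliminary bounds

We have $L\le\sqrt n$, $2^J=n^{o(1)}$, $\log(e+p/k_t)\lesssim L+t$ and $\varepsilon^2\lesssim\eta^2\log n$. Hence, uniformly in $t\le J$, $k_t\to\infty$, $\rho_t\to0$ and

$$\begin{gathered}\frac{k_t\log(e+p/k_t)}{n_t}\lesssim\rho_t^2,\qquad\frac{k_t}{n_t}=o(\rho_t^2),\qquad\frac{s\rho_t^2}{k_t}\lesssim t^4\eta^2,\\ \varepsilon=o(\rho_t),\qquad\varepsilon^2\lesssim\eta,\qquad\varepsilon^3=o(n^{-1/2}).\end{gathered}\tag{A1}$$

On a correct side, let $A=\mathrm{supp}(\delta)$, so that $|A|\lesssim s$. For $f\in\{g,h\}$ and $C^{q+1}$ links,

$$\Big|f^*-\sum_{l\le q}f_l\,(X^\top\delta)^l\Big|\lesssim|X^\top\delta|^{q+1}.\tag{A2}$$

Without clipping this is Taylor's theorem. If clipping occurs, then $|X^\top\delta|\ge1$, and the bound follows from boundedness.

We use three elementary facts without comment.

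- $\|P[VX]\|\lesssim\|V\|_{P,2}$.
- $\|\prod_iX^\top v_i\|_{P,q}\lesssim\prod_i\|v_i\|$ for fixed $q$ and a fixed number of factors.
- $\mathbb E\|V\|_{B,q}^q=\|V\|_{P,q}^q$ for a function $V$ independent of $B$.

We also use the following bound (Vershynin, 2012, Theorem 5.39 and Remark 5.40). If $x\in\mathbb R^k$ has sub-Gaussian norm $O(1)$, then with probability at least $1-2e^{-u}$,

$$\|(\mathbb P_B-P)xx^\top\|_{\rm op}\lesssim\sqrt{(k+u)/|B|}+(k+u)/|B|.\tag{A3}$$

**Lemma 8.** *Let $m=|B|$ and $k\ge1$.*

*(a) For a fixed function $V$, the vector $\mathcal Z=(\mathbb P_B-P)[VX]$ satisfies*

$$\mathbb E\|\mathcal Z\|_{(k)}^2\lesssim\|V\|_{P,2}^2\frac{k\log(e+p/k)}m,\qquad\mathrm{var}\|\mathcal Z\|_{(k)}\lesssim\|V\|_{P,2}^2\frac km,\qquad\|\mathrm{cov}(\mathcal Z)\|_{\rm op}\lesssim\frac{\|V\|_{P,4}^2}m.$$

*(b) If $k\log(e+p/k)\le m$, there is a random $\Lambda$ with $\mathbb E\Lambda^4\lesssim1$ such that $\|\mathbb P_B[VX]\|_{(k)}\le\Lambda\|V\|_{B,2}$ simultaneously for all $V$.*

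*Proof.* (a) Symmetrize. Given the data, each coordinate of the Rademacher average $y$ is sub-Gaussian with variance proxy $\varsigma^2=M^2\|V\|_{B,2}^2/m$. Its conditional expectation therefore obeys

$$\mathbb E\|y\|_{(k)}^2\le ku+\sum_j\mathbb E(y_j^2-u)_+\le ku+4p\varsigma^2e^{-u/(2\varsigma^2)}.$$

Take $u=2\varsigma^2\log(e+p/k)$ and average over the data. The variance bound follows from the Efron–Stein inequality and $\|X\|_{(k)}\le M\sqrt k$. The covariance bound follows from Cauchy–Schwarz.

(b) Let $\Lambda$ be the maximum of $\|X^\top v\|_{B,2}$ over $k$-sparse unit vectors. Apply (A3) and a union bound over the at most $(e+p/k)^{2k}$ supports, then integrate the tail. ∎

### A.2 Proof of Lemma 1

Write $x=X_S$ and $m=|B|$. Let $\mathcal E$ be the event that $\lambda_{\min}(\hat\Sigma)\ge c$ on $\mathbb R^S$ and $\|\mathbb P_Bxx^\top\|_{\rm op}\le C$. It depends only on the design, and $\Pr(\mathcal E^c)\lesssim e^{-cm}$ by (A3).

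For a bounded function $V$, put $b[V]=\mathbf 1_{\mathcal E}\hat\Sigma^{-1}\mathbb P_B[xV]$. Then $\|b[V]\|\lesssim\|V\|_{B,2}$. The truncated refit is $b[U]$, and $\mathbb Eb[\nu]=0$. This proves the bounds on $\|b\|$ and $\|\mu\|$.

Let the subscript $-i$ denote deletion of observation $i$ from all sums. On $\mathcal E\cap\mathcal E_{-i}$,

$$b[V]-b_{-i}[V]=m^{-1}\hat\Sigma^{-1}x_i\{V_i-D_ig_1(X_i)\,x_i^\top b_{-i}[V]\}.$$

The Sherman–Morrison formula gives $|v^\top\hat\Sigma^{-1}x_i|\le|v^\top\hat\Sigma_{-i}^{-1}x_i|$. Given the other observations, the right side has fourth moment $O(\|v\|^4)$ on $\mathcal E_{-i}$. All the events $\mathcal E_{-i}$ hold together with probability tending to one, so the last claim of (a) follows.

Next, $\mathbb E\|b_{-i}[V]\|^2\lesssim\|V\|_{P,2}^2$. The Efron–Stein and Cauchy–Schwarz inequalities give, for unit $v$,

$$\mathrm{var}(v^\top b[V])\le\sum_i\mathbb E\{v^\top(b[V]-b_{-i}[V])\}^2\lesssim\|V\|_{P,4}^2/m+me^{-cm}.$$

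The choice $V=U$ completes (a). On a correct side, $\|U-\nu\|_{P,4}\lesssim\varepsilon$, so the choice $V=U-\nu$ gives the second claim of (b).

Finally, on $\mathcal E$, (A2) yields

$$b-\Pi_S\delta=\hat\Sigma^{-1}\mathbb P_B\big[x\{\nu+Dg_1X^\top(\delta-\Pi_S\delta)+O((X^\top\delta)^2)\}\big].$$

The first term contributes nothing to $\mu$. The vector $\mathbb P_B[xDg_1X^\top(\delta-\Pi_S\delta)]$ is centered by the definition of $\Pi_S$, so its expected squared norm is $O(|S|\,\|\delta-\Pi_S\delta\|^2/m)$. The last term and the event $\mathcal E^c$ contribute $O(\varepsilon^2)$. ∎

### A.3 Proof of Lemma 2

Condition on $S=S_{t+1}$. Put $\Delta=\delta-\Pi_S\delta$ and $F=\Sigma\Delta$. Let $\hat F$ be the vector in (5), and let $I=\mathrm{top}_{k_t}(\hat F)$.

Since $F_S=0$ and $\Delta$ is supported on $S\cup A$, we have $d_{t+1}=\Delta_A^\top F_A$. Hence $\|F_A\|^2\ge\lambda_{\min}(\Sigma)d_{t+1}$. Comparing $\Pi_{S_t}\delta$ with $\Pi_S\delta+F_I/\lambda_{\max}(\Sigma)$ gives

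$$d_t\le d_{t+1}-\|F_I\|^2/\lambda_{\max}(\Sigma)\le(1-c)d_{t+1}+C\|F_{A\setminus I}\|^2.$$

By the choice of $I$,

$$\|F_{A\setminus I}\|^2\lesssim(s/k_t)\|\hat F\|_{(k_t)}^2+\|(\hat F-F)_A\|^2.$$

By (A2), $\hat F=\Sigma(\delta-\mu-\xi)+\zeta+\mathcal Z$. Here $\|\zeta\|\lesssim\varepsilon^2$, and $\mathcal Z$ is as in Lemma 8 with $V=U-Dg_1X^\top b$. Lemmas 1 and 8 and (A1) give

$$\mathbb E\|\hat F\|_{(k_t)}^2\lesssim\varepsilon^2+k_t/n_t+\rho_t^2\lesssim\rho_t^2,\qquad\mathbb E\|(\hat F-F)_A\|^2\lesssim\rho_t^2d_{t+1}+\varepsilon^4+s/n_t.$$

Thus $\mathbb Ed_t\le(1-c/2)\mathbb Ed_{t+1}+Ct^4\eta^2$ for large $n$. Since $d_{J+1}\lesssim\varepsilon^2\lesssim J^2\eta^2$, iteration gives

$$\mathbb Ed_t\lesssim\eta^2\sum_{i\ge0}(1-c/2)^i(t+i)^4\lesssim t^4\eta^2.$$

The last claim holds because $\delta_{S_t^c}$ has $O(s)$ nonzero coordinates and agrees with $\delta-\Pi_{S_t}\delta$ off $S_t$. ∎

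### A.4 Proof of Theorem 3

*Decomposition.* By (2), (A2) and Chebyshev's inequality,

$$\mathbb P_0H(h_0,\bar h^\dagger)=\mathbb P_0H(h^*,\bar h^\dagger)-\ell_1^\top\delta-\delta^\top Q_0\delta+O_P(\varepsilon^3+\varepsilon/\sqrt n).$$

Write $U=\nu+Dg_1X^\top\delta+Dg_2(X^\top\delta)^2+R$, where $|R|\lesssim|X^\top\delta|^3$. Substituting (7) gives the identity

$$\mathbb P_{B_t}[w_tU]-b_t^\top Q_tb_t'=(\ell_t-\ell_{t+1})^\top\delta+\mathbf 1_{\{t=1\}}\delta^\top Q_0\delta+\mathbb P_{B_t}[w_t\nu]+\mathcal R_t,$$

where

$$\mathcal R_t=\mathbb P_{B_t}[w_tR]-(y_t-\ell_{t+1})^\top\delta-(\delta-b_t)^\top Q_t(\delta-b_t').$$

After summing over $t$, it suffices to show that $\sum_t\mathcal R_t$, $\sum_{t\ge2}\mathbb P_{B_t}[w_t\nu]$ and $\ell_{J+1}^\top\delta$ are $o_P(n^{-1/2})$.

*The weights.* Let $\mathbb E_t$ condition on all screening batches and on the stages before $t$. The auxiliary fold counts as part of stage 1. Put $\alpha_1=1$, $\alpha_t=\|\ell_t\|$ for $t\ge2$, and

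$$u_t=\|w_t\|_{B_t,4}+\|z_t(w_t)\|_{(k_t)}/\rho_t.$$

We claim that $\mathbb E_tu_t^2\lesssim\alpha_t^2$.

For $t\ge2$, compare $w_t$ in (6) with $w^*=X^\top\Sigma^{-1}\ell_t$. Its imbalance is $-(\mathbb P_{B_t}-P)[w^*Dg_1X]$, so Lemma 8(a) and (A1) give the claim.

For $t=1$, compare with

$$w^*=\frac{\mathbb E[W\mid X]\,h_1}{\mathbb E[D\mid X]\,g_1}.$$

By (2), $|w^*|\lesssim|\bar h^\dagger-h^{*\dagger}|\lesssim1$. Its imbalance is

$$(\mathbb P_{\rm aux}-P)[Wh_1X]-(\mathbb P_{B_1}-P)[w^*Dg_1X].$$

The $(k_1)$-norm of each term has mean $O(\rho_1)$ and standard deviation $o(\rho_1)$. This proves the claim. It also shows that the penalty in (6) vanishes at $w^*$ with probability tending to one, which gives the stated bound on $w_1$.

*One stage.* Lemma 8(b) gives

$$\|\mathbb P_{B_t}[w_tDg_2(X^\top v)X]\|_{(k_t)}\lesssim\Lambda u_t\|X^\top v\|_{B_t,4}.$$

The analogous bound holds for $Q_0v$, with the bounded $W$ in place of $w_t$. By Hölder's inequality, for fixed $v,v'$,

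$$\mathbb E_t\|Q_tv\|_{(k_t)}\lesssim\alpha_t\|v\|,\qquad\mathbb E_t|v^\top Q_tv'|\lesssim\alpha_t\|v\|\|v'\|.\tag{A4}$$

The refits $b_t=\mu+\xi$ and $b_t'=\mu+\xi'$ are conditionally independent of each other and of $Q_t$. By Lemma 1, $\mathbb E_t\|b_t\|\lesssim\varepsilon+\sqrt{k_t/n_t}\lesssim\rho_t$. Therefore $\mathbb E_t\|y_t\|_{(k_t)}\lesssim\rho_t\alpha_t$. Since $\ell_{t+1}$ keeps at most $3k_t$ coordinates of $y_t$,

$$\mathbb E_t\alpha_{t+1}\le C\rho_t\alpha_t.\tag{A5}$$

The vector $y_t-\ell_{t+1}$ vanishes on $S_t$ and has sup-norm at most $\|y_t\|_{(k_t)}/\sqrt{k_t}$. By Lemma 2 and (A1),

$$\mathbb E_t|(y_t-\ell_{t+1})^\top\delta|\lesssim\alpha_t\rho_t\sqrt{sd_t/k_t}\lesssim\alpha_t(t^4\eta^2+d_t).$$

Now put $\Delta=\delta-\mu$. Lemma 1 gives $\|\Delta\|^2\lesssim d_t+\eta^2$ and $\|\Delta\|\lesssim\varepsilon$. We have

$$(\delta-b_t)^\top Q_t(\delta-b_t')=\Delta^\top Q_t\Delta-\xi^\top Q_t(\delta-b_t')-\Delta^\top Q_t\xi'.$$

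By (A4), the first term has conditional absolute mean $O(\alpha_t(d_t+\eta^2))$. In the other two, integrate first over $\xi$ or $\xi'$. Each is centered, is supported on $S_t$, and has covariance $O(1/n_t)$. By (A4), both terms have conditional absolute mean $O(\alpha_t\rho_t/\sqrt{n_t})$.

Also $\mathbb E_t|\mathbb P_{B_t}[w_tR]|\lesssim\alpha_t\varepsilon^3$. Altogether,

$$\mathbb E_t|\mathcal R_t|\lesssim\alpha_t\big(d_t+t^4\eta^2+L^{-1/4}n^{-1/2}+\varepsilon^3\big).$$

Since $w_t$ depends on $B_t$ only through its design, $\mathbb E_t|\mathbb P_{B_t}[w_t\nu]|\lesssim\alpha_t/\sqrt{n_t}$.

*Summation.* By (A5), the mean of $\alpha_t$ given the screening is at most $\prod_{i<t}C\rho_i$. For large $n$, $C\rho_i\le2^{-i/2}$ for every $i$. The $d_t$ are functions of the screening, so Lemma 2 gives

$$\sum_t\mathbb E|\mathcal R_t|\lesssim\eta^2+L^{-1/4}n^{-1/2}+\varepsilon^3,\qquad\sum_{t\ge2}\mathbb E|\mathbb P_{B_t}[w_t\nu]|\lesssim\rho_1n^{-1/2},\qquad\mathbb E\|\ell_{J+1}\|\le2^{-J^2/4}.$$

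All three are $o(n^{-1/2})$. ∎

### A.5 Proof of Lemma 4

Condition on the screening. On either side,

$$G:=\mathbb E\hat G=P[W(h^{\circ\dagger})(h_1+2h_2X^\top\mu)X].$$

Given its three refits, $\hat G$ has covariance $O(1/n)$ by Lemma 8(a). For unit $v$, the conditional mean of $v^\top\hat G$ is affine in each refit, with a gradient of norm $O(1)$. The Efron–Stein inequality over the three refits and Lemma 1(a) then give $\|\mathrm{cov}(\hat G)\|_{\rm op}\lesssim1/n$.

The set $I$ is independent of the last two replicates, and $|I|\le3k=o(n)$. Hence

$$\langle\hat G_I^{(2)},\hat G_I^{(3)}\rangle=\|G_I\|^2+O_P\big(\|G_I\|/\sqrt n+\sqrt k/n\big).\tag{A6}$$

Now fix a correct side and put $\Delta=\delta-\mu$. Lemmas 1 and 2 give $\|\Delta\|=O_P(\eta)$. By (A2),

$$h^*-h^\circ=(h_1+2h_2X^\top\mu)X^\top\Delta+h_2(X^\top\Delta)^2+O(|X^\top\delta|^3).\tag{A7}$$

*The correct side is not rejected.* In (11), this side is tested through $\hat G^\dagger$. By (2) and (A7), $\|G^\dagger\|\lesssim\|h^*-h^\circ\|_{P,4}=O_P(\eta)$. By (A6), the inner product in (11) is $o_P(n^{-1/2})$.

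Given its refits, the mean of $\hat G^\dagger$ has norm of order at most

$$\|h^*-\tilde h\|_{P,4}=O_P(\varepsilon+\sqrt{k/n})=o_P(\rho_1).$$

By Lemma 8(a), the centered part has $(k)$-norm at most $C\rho_1+o_P(\rho_1)$. So (11) rejects with probability $o(1)$ if $C_0>C$. The statistic in (12) is $O_P(\varepsilon)=o_P(1/\log n)$.

*The bias.* Work on the event that the opposite side is not rejected. Then (A6) gives $\|G_I\|=O_P(n^{-1/4})$. Moreover,

$$\|G_{A\setminus I}\|\le C_0\rho_1\sqrt{|A|/k}+\|(\hat G^{(1)}-G)_A\|=O_P(\eta).$$

Since $\Delta$ is supported on $I\cup A$, we get $G^\top\Delta=O_P(\eta n^{-1/4})=o_P(n^{-1/2})$. By (A7), the bias equals $-G^\top\Delta+O_P(\eta^2+\varepsilon^3)$. ∎

### A.6 Proof of Theorem 5

Fix a correct side. By Lemma 4, with probability tending to one, one of two cases occurs. If the opposite side is rejected, $\hat\tau$ is $\hat\tau_{\rm SC}$ of the correct side. Otherwise it is $\hat\tau_{\rm RF}$.

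*Step 1: representation.* We show that in each case

$$\hat\tau-\tau=(\mathbb P_0-P)H(h^*,f^\dagger)+\mathbb P_B[w\nu]+o_P(n^{-1/2}).\tag{A8}$$

Here $f^\dagger$ is $\bar h^\dagger$ or $\tilde h^\dagger$ respectively, and $(w,B)$ is the attached pair of the correct side. The first case is Theorem 3.

In the second case, write $\tilde W=W(\tilde h^\dagger)$ and $W^\circ=W(h^{\circ\dagger})$. Since $\|\tilde h-h^*\|_{P,4}=o_P(1)$, (2) gives

$$\hat\tau_{\rm RF}-\tau=(\mathbb P_0-P)H(h^*,\tilde h^\dagger)+P[\tilde W(\tilde h-h^*)]+o_P(n^{-1/2}).\tag{A9}$$

Split the middle term as

$$P[\tilde W(\tilde h-h^\circ)]+P[(\tilde W-W^\circ)(h^\circ-h^*)]+P[W^\circ(h^\circ-h^*)].$$

The third part is $o_P(n^{-1/2})$ by Lemma 4. The second is centered and affine in each opposite refit, with gradient $O_P(\eta)$. It is therefore $O_P(\eta/\sqrt n)$. For the first, use

$$\tilde h-h^\circ=h_1X^\top\xi_1+h_2\{(X^\top\xi_1)(X^\top b_2)+(X^\top\mu)(X^\top\xi_2)\}.$$

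After integration, each term in braces pairs some $\xi_i$ with an independent vector of norm $o_P(1)$. It thus contributes $o_P(n^{-1/2})$. The same holds for replacing $P[\tilde Wh_1X_S]$ by $\hat\ell$, since their difference has norm $O_P(\sqrt{|S|/n})$. Hence

$$P[\tilde W(\tilde h-h^*)]=\hat\ell^\top\xi_1+o_P(n^{-1/2}),\tag{A10}$$

and Lemma 1(b) gives (A8).

*Step 2: normality.* For each case, let $\mathcal G$ be generated by the design of $B$ and by all data outside $B$ and the main fold. The tests, $f^\dagger$ and $w$ are $\mathcal G$-measurable. Given $\mathcal G$, the leading terms of (A8) form a sum of independent centered variables. Its variance is $\sigma^2/n$, where

$$\sigma^2=\mathrm{var}_PH(h^*,f^\dagger)+\frac n{|B|}\,\mathbb P_B\big[w^2\,\mathbb E(\nu^2\mid X,D)\big].$$

Both $\|H(h^*,f^\dagger)\|_{P,4}$ and $\|w\|_{B,4}$ are $O_P(1)$, by Lemma 1(a) and Theorem 3. In particular $\sigma=O_P(1)$.

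We next bound $\sigma$ from below. If the correct side is the PS, then $\sigma^2\ge P[\mathrm{var}(Y\mid X,T=1)/\pi]\ge1/M$. If it is the OR, then $\sigma^2\gtrsim\|f^\dagger\|_{P,2}^2+\|Dw\|_{B,2}^2$. In the first case $f^\dagger=1/\bar\pi\ge1$. In the second, the intercept belongs to $S$, so $\mathbb P_B[wDg_1]$ is the first coordinate of $\hat\ell$. Thus

$$\mathbb P_B[wDg_1]+P[Tf^\dagger g_1]=Pg_1+o_P(1),\qquad Pg_1\gtrsim1.$$

In all cases $\sigma\gtrsim1$ with probability tending to one. Lyapunov's theorem, applied given $\mathcal G$ on each of the two events, yields $\sqrt n(\hat\tau-\tau)/\sigma\rightsquigarrow\mathcal N(0,1)$.

*Step 3: variance estimation.* We have $\|\hat H-H(h^*,f^\dagger)\|_{P,2}=o_P(1)$ and $\|\hat H\|_{P,4}=O_P(1)$. Also

$$\|w(U-\nu)\|_{B,2}\le\|w\|_{B,4}\|g^*-g_0\|_{B,4}=o_P(1).$$

By the conditional Chebyshev inequality, the corresponding terms of (14) estimate the two terms of $\sigma^2$ consistently.

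For $\hat\tau_{\rm RF}$ there is one more term, involving $w^\dagger$. By (2),

$$\|\hat\ell^\dagger\|\lesssim\|\tilde h-h^*\|_{P,2}+O_P\big(\sqrt{|S^\dagger|/n}\big)=o_P(1),$$

so that term is $o_P(1)$ by Lemma 1(a). This proves (i).

*Step 4: efficiency.* In the first case, boundedness gives $\|\bar h^\dagger-h^{*\dagger}\|_{P,4}=o_P(1)$. Theorem 3 then gives $\|w\|_{B,4}=o_P(1)$.

In the second case, the opposite side passed (12). On that event, consistency of $\bar g^\dagger$ gives

$$P[D^\dagger(g^{*\dagger}-g_0^\dagger)^2]=P[U^\dagger(\bar g^\dagger-g_0^\dagger)]+o_P(1)=o_P(1).$$

By Lemma 1(a), the opposite refits are $o_P(1)$, so $\|\tilde h^\dagger-h^{*\dagger}\|_{P,2}=o_P(1)$. By (2), $\|\hat\ell\|=o_P(1)$, and hence $\|w\|_{B,4}=o_P(1)$.

In both cases (A8) reduces to $\hat\tau-\tau=\mathbb P_0\mathsf{IF}+o_P(n^{-1/2})$. Each fold is the main fold in exactly one of the finitely many shifts. Averaging proves (ii). ∎

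### A.7 Proof of Theorem 6

Let $\lambda=\log(p/N)$, $q=\min\{s-1,\lfloor\sqrt{N/\lambda}\rfloor\}$ and $\kappa^2=c_1\lambda/N$, where $c_1\le1$ is a small constant. Take $X=(1,V)$ with $V$ uniform on $\{\pm1\}^{p-1}$.

Form $q$ disjoint blocks of $\lfloor(p-1)/q\rfloor$ coordinates. Let $A$ contain one coordinate from each block, chosen independently and uniformly. Put $t_A=\kappa\sum_{j\in A}V_j$, so that $|t_A|\le1$.

In every distribution below, $Y(0)=0$, and $Y(1)\in\{\pm M\}$ is independent of $T$ given $X$. Under $P_A$, let $\pi=\phi(t_A)$ and $r=\psi(t_A)$. Under $P_\varnothing$, let $\pi$ and $r$ be the constants

$$\pi_0=\mathbb E\phi(t_A),\qquad r_0=\mathbb E[\phi(t_A)\psi(t_A)]/\pi_0.$$

These constants are GLMs with intercepts in $[-1,1]$. For large $M$, all these distributions belong to $\mathcal P$ with both sides correct. Since $\phi'$ and $\psi'$ are bounded below on $[-1,1]$,

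$$\tau(P_\varnothing)-\tau(P_A)=\mathrm{cov}\{\phi(t_A),\psi(t_A)\}/\pi_0\gtrsim q\kappa^2.$$

This gap does not depend on $A$ and has the order stated in the theorem.

The pair $o=(T,Y)$ takes three values and has the same marginal law under $P_A$ and $P_\varnothing$. The likelihood ratio is therefore $f_o(t_A)$, where $f_o$ is $C$-Lipschitz and $\mathbb E_Vf_o(t_A)=1$.

Let $A'$ be an independent copy of $A$. Given $A$, $A'$ and $V_{A\cap A'}$, the variables $f_o(t_A)$ and $f_o(t_{A'})$ are independent. Their common conditional mean is a $C$-Lipschitz function of $t_{A\cap A'}$. Hence

$$\mathbb E_\varnothing[f_o(t_A)f_o(t_{A'})]\le1+C^2\kappa^2|A\cap A'|.$$

The overlap $|A\cap A'|$ is binomial, with $q$ trials and success probability at most $4q/p$. Choose $c_1$ with $C^2c_1\le1/2$. Since $q^2\le N$,

$$1+\chi^2\big(\mathbb E_AP_A^{\otimes N},P_\varnothing^{\otimes N}\big)\le\mathbb Ee^{\lambda|A\cap A'|/2}\le\exp\Big(\frac{4q^2}p\sqrt{\frac pN}\Big)\le\exp\big(4\sqrt{N/p}\big)\to1.$$

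The two error probabilities of any test between $P_\varnothing^{\otimes N}$ and the mixture therefore sum to at least $1-o(1)$. Thresholding $\check\tau$ at the midpoint of the gap proves the theorem. ∎

## Appendix B. Proof of the result concerning Section 4

We prove Theorem 7. Condition on the training fold. Here $\varepsilon^{K+1}=o(n^{-1/2})$, so (12) rejects a correct side with probability $o(1)$.

Since $p=o(n)$, the proof of Lemma 1 applies with $S=\{1,\dots,p\}$. On every fold, with probability tending to one, $\|\hat\Sigma^{-1}\|_{\rm op}\lesssim1$ and $\|\mathbb P_B[XV]\|\lesssim\|V\|_{B,2}$ for all $V$. For $v$ independent of $B$, the weights $w_v=v^\top\hat\Sigma^{-1}X$ satisfy $\|w_v\|_{B,4}=O_P(\|v\|)$. Also $\|\mathbb P_B[X\nu]\|=O_P(\sqrt{p/n})=o_P(1)$.

By induction in (15), $\|b^{(t)}\|=O_P(1)$ on either side. The same induction gives $\|b^{(t)}\|=o_P(1)$ on any event on which $\|g^*-g_0\|_{P,2}=o_P(1)$.

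**Lemma 9.** *On a correct side, for $0\le t\le K$, we can write $b^{(t)}=\mu+\xi$ with $\|\mu-\delta\|=O_P(\varepsilon^{t+1})$ and $\|\xi\|=o_P(1)$. For every $v$ independent of the folds of $b^{(t)}$, $v^\top\xi=O_P(\|v\|/\sqrt n)$. If $t\ge1$, then also*

$$v^\top\xi=\mathbb P_B[w_v\nu]+o_P(\|v\|/\sqrt n).$$

*Proof.* For $t=0$, take $\mu=\xi=0$. For $t\ge1$, decompose the copies of $b^{(t-1)}$ as $b_i=\mu_i+\xi_i$. Define $\mu$ by (15), with $U-\nu$ in place of $U$ and $\mu_i$ in place of $b_i$. By (A2),

$$\mu-\delta=\hat\Sigma^{-1}\mathbb P_B\Big[DX\Big\{\sum_{l=2}^Kg_l\Big((X^\top\delta)^l-\prod_{i\le l}X^\top\mu_i\Big)+O(|X^\top\delta|^{K+1})\Big\}\Big].$$

The $\mu_i$ are independent of $B$ and lie within $O_P(\varepsilon^t)$ of $\delta$. The braces therefore have empirical norm $O_P(\varepsilon\cdot\varepsilon^t+\varepsilon^{K+1})$. This gives the bound on $\mu-\delta$.

Telescoping the products gives

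$$\xi=\hat\Sigma^{-1}\mathbb P_B[X\nu]-\sum_{i=1}^K\hat\Sigma^{-1}\mathbb P_B[DV_iXX^\top]\xi_i,$$

where

$$V_i=\sum_{l=\max(i,2)}^Kg_l\prod_{j<i}X^\top\mu_j\prod_{i<j\le l}X^\top b_j.$$

Every summand of $V_i$ contains at least one linear factor, and all the vectors involved are $o_P(1)$ and independent of $B$. Hence $\|V_i\|_{B,4}=o_P(1)$. Likewise $\|X^\top\xi_i\|_{B,4}=o_P(1)$, so $\|\xi\|=o_P(1)$.

Finally,

$$v^\top\xi=\mathbb P_B[w_v\nu]-\sum_iv_i^\top\xi_i,\qquad v_i=\mathbb P_B[w_vDV_iX].$$

The vector $v_i$ is independent of the folds of $b_i$, and $\|v_i\|\lesssim\|w_v\|_{B,4}\|V_i\|_{B,4}=o_P(\|v\|)$. The induction hypothesis gives $v_i^\top\xi_i=o_P(\|v\|/\sqrt n)$. The leading term is centered given $v$ and the design, and is $O_P(\|v\|/\sqrt n)$. ∎

*Proof of Theorem 7.* Fix a correct side. Apply (A2), Lemma 9 with $t=K$, and the same telescoping to $\tilde h$. This gives

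$$\tilde h-h^*=h_1X^\top\xi_1+\sum_{i=1}^KV_i'\,X^\top\xi_i+R,\qquad\|R\|_{P,4}=O_P(\varepsilon^{K+1}),$$

where $V_i'$ is $V_i$ with $h_l$ in place of $g_l$. In particular $\|\tilde h-h^*\|_{P,4}=o_P(1)$.

The function $\tilde W=W(\tilde h^\dagger)$ has $\|\tilde W\|_{P,4}=O_P(1)$, so (A9) holds. Each vector $P[\tilde WV_i'X]$ is $o_P(1)$ and independent of the folds of $b_i$. Likewise $\hat\ell-P[\tilde Wh_1X]$ is $O_P(\sqrt{p/n})$ and independent of the folds of $b_1$. Lemma 9 therefore gives (A10), and then (A8) with $f^\dagger=\tilde h^\dagger$.

Steps 2 and 3 of Section A.6 now apply as they do to $\hat\tau_{\rm RF}$, with $S=\{1,\dots,p\}$. This proves (i).

For (ii), if the opposite side is rejected, then $\tilde h^\dagger=\bar h^\dagger$ is consistent. If it is not rejected, Step 4 gives $\|g^{*\dagger}-g_0^\dagger\|_{P,2}=o_P(1)$. Its copies of $b^{(K)}$ are then $o_P(1)$, so $\tilde h^\dagger$ is again consistent. In both cases $\|\hat\ell\|=o_P(1)$, and (A8) reduces to $\hat\tau_K-\tau=\mathbb P_0\mathsf{IF}+o_P(n^{-1/2})$. Averaging over the shifts completes the proof. ∎
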